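# Rationality of moduli spaces of sheaves on rational surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth complex projective rational surface. We prove that every irreducible component of every moduli space of stable torsion-free sheaves on $X$ is birational to a space of tuples of $m\times m$ matrices modulo simultaneous conjugation, where $m$ divides the class of the sheaves in $K_0(X)$. There is no hypothesis on the polarization, the rank or the Chern classes. In particular, all components are rational when the class is primitive, and also when the rank is at most five.

## 1. Introduction

We work over $\mathbb C$. Let $X$ be a smooth projective rational surface and $H$ an ample divisor. The invariants $(r,c_1,\chi)$ identify $K_0(X)$ with $\mathbb Z\oplus\operatorname{Pic}X\oplus\mathbb Z$. For an element $v$ of a lattice, let $h(v)$ be the largest integer dividing $v$, with $h(0)=0$.

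For $v\in K_0(X)$ of positive rank, let $M_H(v)$ be the moduli space of Gieseker stable torsion-free sheaves of class $v$. It contains the moduli space of $\mu$-stable bundles as an open subscheme. It can be disconnected, with components of different dimensions [CH]. Irreducible components always carry their reduced structure.

If $X\ne\mathbb P^2$, we fix a birational morphism from $X$ to a Hirzebruch surface. We write $\pi:X\to\mathbb P^1$ for the induced ruling and $F$ for the class of a fibre.

It is a long-standing problem to decide whether the components of $M_H(v)$ are rational.

### Previous results

* **The plane.** Schofield [S2] proved that moduli spaces of stable bundles on $\mathbb P^2$ are birational to tuples of $h(v)\times h(v)$ matrices modulo conjugation. This rests on his analogous theorem for quivers [S1].
* **Rank two.** Costa and Miró-Roig [CM] proved rationality on every rational surface for $c_2\gg0$. For arbitrary $c_2$, Aprodu, Costa and Miró-Roig [ACM, Theorems 4.4 and 4.5] proved that every component of the moduli space of stable bundles is rational if $c_1\cdot F$ is odd, and stably rational otherwise. They present this as evidence that the components are always rational.
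* **Higher rank.** Walter [W] proved irreducibility when $H\cdot(K_X+F)<0$. Li and Qin [LQ] obtained unirationality results, and rationality in some rank three cases.

Halic [Ha] states rationality results for $c_1=0$, including all the spaces on $\mathbb P^2$ with $c_2\ge r$. For $c_2=r$ this statement would settle Procesi's problem below, which is still regarded as open [Be]. We neither use nor recover it.

### New results

**Theorem A.** *Let $X$, $H$ and $v$ be as above, and let $M$ be any irreducible component of $M_H(v)$. There are a divisor $m$ of $h(v)$ and an integer $p\ge0$, with $p\geq 2$ if $m\ge2$, such that*
$$\mathbb C(M)\cong\mathbb C(\operatorname{Mat}_m^{\,p})^{\mathrm{PGL}_m}.$$
*One can take $m=h(v)$ if $X=\mathbb P^2$, or if $H\cdot(K_X+F)<0$, or if $c_2$ is sufficiently large in terms of $X,H,r,c_1$.*

Theorem 5.2 identifies $m$ in general.

Put $Z(m)=\mathbb C(\operatorname{Mat}_m^2)^{\mathrm{PGL}_m}$. Procesi's problem asks whether this field is rational. It is rational for $m\le4$ by Procesi and Formanek [P, F], and for $m=5$ by a recent preprint of Belmans [Be]. It is stably rational when $m$ divides $420$, by [BL] and the coprime reduction of Katsylo and Schofield.

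**Corollary B.** *Let $X$ be any smooth projective rational surface and $H$ any polarization.*

1. *If $h(v)\le5$, every component of $M_H(v)$ is rational. This covers all primitive classes of any positive rank, and all classes of rank at most five.*
2. *If $h(v)$ divides $420$, every component is stably rational, and is rational if also $c_2\gg0$.*
3. *The components of all the spaces $M_H(v)$ on $(X,H)$ are stably rational if and only if all the fields $Z(m)$ are stably rational.*

In rank two, part 1 settles the question left open in [ACM]. Only the case $h(v)=5$ uses [Be]. Part 3 shows that the restriction on $h(v)$ cannot be removed without solving the stable form of Procesi's problem, which we do not do.

### Method and credits

Our reduction resembles the method by which Bartocci, Bruzzo, Lanza and Rava construct ADHM data on Hirzebruch surfaces [BBLR, §§3–4 and Appendix A]. They restrict to sheaves that are trivial on a fibre, which turns a matrix pencil into a single matrix. They then normalize the blocks of a monad one at a time, passing to the stabilizer at each step. The non-reductive gauge group shrinks to one general linear group acting by conjugation.

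In higher rank such normalizations cannot be carried out explicitly. We show that they can be carried out birationally if at each step one forgets the unipotent radical of the stabilizer. Only three kinds of building block then occur (Theorem 3.3).

The procedure is related to the reduction algorithm for matrix problems [D]. The use of weights of scalar automorphisms comes from [KS, S1, Ho], and the block $W_m$ from the Procesi–Formanek description of $Z(m)$. The geometry in Proposition 5.1 follows Walter [W]. Filtrations along the generic fibre are a standard tool, used in rank two in [ACM] together with a countability argument like Lemma 4.2.

## 2. Generic properties of stacks

In Sections 2 and 3, *stack* means a smooth irreducible algebraic stack of finite type over $\mathbb C$ with affine diagonal. Points are $\mathbb C$-points, and $G_x$ is the automorphism group of $x$. A property holds for *general* $x$ if it holds on a dense open substack. We freely replace stacks by dense open substacks. We write $\mathcal X\sim\mathcal Y$ if the two stacks are birational, that is, have isomorphic dense open substacks.

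**Lemma 2.1.** *A dominant morphism that is fully faithful on the groupoids of points is birational.*

*Proof.* It is injective on automorphism groups, hence representable. Its base change to a smooth atlas of the target is an injective morphism of smooth algebraic spaces. After shrinking the target it is smooth, by generic smoothness. An injective smooth morphism is an open immersion. ∎

**Definition.** A *unipotent map* $f:\mathcal X\dashrightarrow\mathcal Y$ is a dominant morphism, defined on a dense open substack, such that:

* $f$ is full on points, that is, injective on isomorphism classes and surjective on automorphism groups;
* each kernel $U_x=\ker(G_x\to G_{f(x)})$ is unipotent.

Unipotent maps are stable under composition, products, and base change to the total space $\operatorname{Tot}(\mathcal E)$ of a vector bundle on the target.

By a *bundle* on $\mathcal X$ we mean a coherent sheaf on a dense open substack, considered up to shrinking. It is locally free after shrinking. Bundles form an abelian category in which every object has finite length. The words *simple*, *split* and *trivial*, applied to bundles, refer to this category.

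After shrinking, $\mathcal X$ is a gerbe over a variety $\overline{\mathcal X}$ [St, Tag 06RC]. The inertia invariants in $\mathcal Hom(\mathcal E,\mathcal F)$ descend to $\overline{\mathcal X}$. By generic freeness, their formation commutes with base change over a dense open subset. Thus:

> $(*)$ For general $x$, the spaces $\operatorname{Hom}_{G_x}(\mathcal E_x,\mathcal F_x)$ are the fibres of a vector bundle on $\overline{\mathcal X}$. Its rational sections are the morphisms $\mathcal E\to\mathcal F$.

**Lemma 2.2.**

1. *If $\operatorname{Hom}_{G_x}(\mathcal E_x,\mathcal F_x)\ne0$ for general $x$, there is a nonzero morphism $\mathcal E\to\mathcal F$.*
2. *If $G_x$ acts trivially on $\mathcal F_x$ for general $x$, then $\mathcal F$ is trivial.*
3. *A short exact sequence of bundles splits if its general fibre splits $G_x$-equivariantly.*
4. *Pullback along a unipotent map is fully faithful on bundles.*

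*Proof.* Part 1 follows from $(*)$. For part 2, take a basis of rational sections in $(*)$ with $\mathcal E=\mathcal O$.

For part 3, let $\mathcal E\to\mathcal E''$ be the surjection. The map $\operatorname{Hom}(\mathcal E'',\mathcal E)\to\operatorname{Hom}(\mathcal E'',\mathcal E'')$ is surjective, because it is so on the general fibres in $(*)$.

For part 4, the induced map $\overline{\mathcal X}\to\overline{\mathcal Y}$ is dominant and injective, hence birational. Since $G_x\to G_{f(x)}$ is surjective, pullback identifies the fibres in $(*)$. ∎

Write $\mathcal E\preceq\mathcal F$ if, for general $x$, every composition factor of the $G_x$-module $\mathcal E_x$ occurs in $\mathcal F_x$. Multiplicities are ignored. This relation is transitive and is preserved by dominant pullback. Tensoring composition series shows that
$$\mathcal E\preceq\mathcal F\quad\Longrightarrow\quad\operatorname{End}\mathcal E\preceq\operatorname{End}\mathcal F, \tag{1}$$
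where $\operatorname{End}$ denotes the endomorphism bundle. We often omit pullbacks from the notation.

## 3. The reduction theorem

Let $N_m\subset\mathrm{GL}_m$ be the group of monomial matrices. Write $\mathfrak{sl}_m=\mathfrak t_m\oplus\mathfrak o_m$ for the decomposition into diagonal and off-diagonal parts. All groups act on these spaces by conjugation. The *blocks of size $m$* are the following stacks.

| Block | Range | General stabilizer |
|---|---|---|
| $R_m=B\mathrm{GL}_m$ | $m\ge1$ | $\mathrm{GL}_m$ |
| $T_m=[\mathfrak t_m/N_m]$ | $m\ge2$ | the diagonal torus |
| $W_m=[(\mathfrak t_m\oplus\mathfrak o_m)/N_m]$ | $m\ge2$ | the scalars |

Each block has a tautological bundle of rank $m$. Diagonalizing a general matrix gives
$$[\mathfrak{sl}_m/\mathrm{GL}_m]\sim T_m, \tag{2}$$
compatibly with tautological bundles. By definition, $W_m$ is the total space of the bundle $\mathfrak o_m$ on $T_m$.

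A *standard stack* is a product $\mathcal S=\mathbb A^n\times\prod_i\mathcal S_i$ of an affine space and blocks $\mathcal S_i$ of sizes $m_i$. Its *size* is $|\mathcal S|=\sum m_i$. Its *index* is $\gcd(m_i)$, or $0$ if there are no blocks. Its *tautological bundle* is $V=\bigoplus V_i$, the sum of those of the blocks. Its general stabilizer is reductive.

**Lemma 3.1.** *On a standard stack, $\operatorname{End}V$ is a direct sum of bundles of the following four kinds, and each of these is simple:*

* (a) *the trivial line bundle;*
* (b) *$\mathfrak{sl}(V_i)$, where $\mathcal S_i=R_m$ and $m\ge2$;*
* (c) *$\mathfrak o_m$, where $\mathcal S_i=T_m$;*
* (d) *$\operatorname{Hom}(V_i,V_j)$, where $i\ne j$.*

*Proof.* By Lemma 2.2(2), the diagonal part of $\operatorname{End}V_i$ on $T_m$ is trivial, and so is all of $\operatorname{End}V_i$ on $W_m$. This gives the decomposition. The bundles (a) and (b) have irreducible fibres, so they are simple.

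Write $\mathcal S=[L/G]$, where $G$ is the product of the groups defining the blocks and $L$ is a representation of $G$. In case (c), the diagonal torus of $N_m$ acts trivially on $L$ and acts on $\mathfrak o_m$ with distinct weights. A subbundle is therefore a sum of root lines. Since $N_m$ permutes these transitively, (c) is simple.

In case (d), extend a subbundle to an equivariant coherent subsheaf $\mathcal F$ of $\mathcal O_L\otimes\operatorname{Hom}(\mathbb C^{m_i},\mathbb C^{m_j})$. The scalars of the $i$-th and $j$-th factors of $G$ act trivially on $L$, and act on $\mathcal F$ with weights $-1$ and $1$. Taking the derived fibre at the origin gives
$$\operatorname{rk}\mathcal F=\sum_q(-1)^q\dim\operatorname{Tor}_q^{\mathcal O_L}(\mathcal F,\mathbb C_0).$$
Each Tor group is a representation of $N_{m_i}\times N_{m_j}$. Its torus weights $(\lambda,\mu)\in\mathbb Z^{m_i}\times\mathbb Z^{m_j}$ have coordinate sums $-1$ and $1$.

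The sum of the vectors in the $\mathfrak S_{m_j}$-orbit of $\mu$ has the form $(c,\dots,c)$. Adding coordinates shows that this orbit has $m_jc$ elements. Likewise, the cardinality of the orbit of $\lambda$ is divisible by $m_i$. Weight multiplicities are constant on orbits, so $m_im_j$ divides $\operatorname{rk}\mathcal F$. Hence (d) is simple. ∎

An *affine bundle* with *linear part* $\mathcal E$ is a torsor under the vector bundle $\mathcal E$. Equivalently, it is the preimage of $1$ in an extension $0\to\mathcal E\to\widetilde{\mathcal E}\to\mathcal O\to0$.

**Lemma 3.2.** *Let $f:\mathcal X\dashrightarrow\mathcal S$ be a unipotent map to a standard stack. Let $\mathcal Y\to\mathcal X$ be an affine bundle whose linear part $\mathcal Q$ is simple and satisfies $\mathcal Q\preceq\operatorname{End}V$. Then one of the following holds:*

1. *the composite $\mathcal Y\dashrightarrow\mathcal S$ is unipotent;*
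2. *this composite lifts to a unipotent map $\mathcal Y\dashrightarrow\operatorname{Tot}(\mathcal D)$, where $\mathcal D$ is one of the bundles* (a)–(d).

*Proof.* We first show that $\mathcal Q$ descends to $\mathcal S$. For $\mathcal D$ as in Lemma 3.1, the general fibres of $f^*\mathcal D$ are semisimple, because $G_x$ acts through its reductive quotient $G_{f(x)}$. So $f^*\mathcal D$ is semisimple by Lemma 2.2(3). Its endomorphism ring is a division ring by Lemma 2.2(4). Hence $f^*\mathcal D$ is simple.

For general $x$, a simple quotient of $\mathcal Q_x$ embeds in the semisimple module $(\operatorname{End}V)_{f(x)}$. By Lemma 2.2(1) there is a nonzero morphism $\mathcal Q\to f^*\operatorname{End}V$. Therefore $\mathcal Q\cong f^*\mathcal D$ for some $\mathcal D$ in the list.

It follows that $U_x$ acts trivially on $\mathcal Q_x$. It therefore acts on the affine space $\mathcal Y_x$ by translations, through a homomorphism $U_x\to\mathcal Q_x$. After shrinking, the groups $U_x$ form a smooth group scheme, and differentiation gives a morphism of bundles $\operatorname{Lie}U\to\mathcal Q$. Since $U_x$ is unipotent and the characteristic is zero, $U_x$ and $\operatorname{Lie}U_x$ have the same image in $\mathcal Q_x$. As $\mathcal Q$ is simple, this morphism is surjective or zero.

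If it is surjective, $U_x$ is transitive on $\mathcal Y_x$. Let $y,y'$ lie over $x,x'$. Any isomorphism $f(x)\to f(x')$ lifts to an isomorphism $x\to x'$, which we can correct by $U_{x'}$ so that it carries $y$ to $y'$. The kernel of $G_y\to G_{f(x)}$ lies in $U_x$. So alternative 1 holds.

If it is zero, $G_x$ acts on $\widetilde{\mathcal Q}_x$ through the reductive group $G_{f(x)}$. The extension defining $\mathcal Y$ then splits by Lemma 2.2(3). So $\mathcal Y\cong\operatorname{Tot}(f^*\mathcal D)$ after shrinking $\mathcal X$, and alternative 2 holds. ∎

Given $f:\mathcal X\dashrightarrow\mathcal S$, an *admissible tower* over $\mathcal X$ is a sequence
$$\mathcal Y=\mathcal Y_k\to\dots\to\mathcal Y_0=\mathcal X$$
in which each $\mathcal Y_j$ is an affine bundle over a dense open substack of $\mathcal Y_{j-1}$, with linear part $\preceq\operatorname{End}V$.

**Theorem 3.3.** *Let $\mathcal X\dashrightarrow\mathcal S$ be a unipotent map to a standard stack, and let $\mathcal Y\to\mathcal X$ be an admissible tower. Then there is a unipotent map from $\mathcal Y$ to a standard stack $\mathcal S'$, with tautological bundle $V'$, such that:*

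* *$|\mathcal S'|\le|\mathcal S|$;*
* *$\mathcal S'$ and $\mathcal S$ have the same index;*
* *$V\preceq V'$ on $\mathcal Y$.*

*Proof.* We use lexicographic induction on $(|\mathcal S|,e)$, where $e$ is the relative dimension of the tower. If $e=0$ there is nothing to prove. This includes the case $|\mathcal S|=0$.

Suppose $e>0$. Push out the first affine bundle of positive rank along a simple quotient of its linear part. This factors the tower as $\mathcal Y\to\mathcal Y'\to\mathcal X$, where $\mathcal Y'\to\mathcal X$ is as in Lemma 3.2 and $\mathcal Y\to\mathcal Y'$ is a tower of relative dimension less than $e$.

It suffices to prove the theorem for $\mathcal Y'\to\mathcal X$. Indeed, by (1), the remaining tower is then admissible for the new standard stack, and induction applies to it. By Lemma 3.2, it therefore suffices to treat $\operatorname{Tot}(\mathcal D)\to\mathcal S$ for the four kinds of $\mathcal D$.

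In case (a), the total space is $\mathcal S\times\mathbb A^1$. In case (b), it is birational by (2) to the stack obtained by replacing $R_m$ with $T_m$. In case (c), it is obtained by replacing $T_m$ with $W_m$. In all three cases the size, index and tautological bundle are unchanged.

In case (d), where $\mathcal D=\operatorname{Hom}(V_i,V_j)$, we reverse the order in which the bundles are added. Put $a=m_i$ and $b=m_j$. Let $\mathcal S^0$ be obtained from $\mathcal S$ by replacing the $i$-th and $j$-th blocks with $R_a$ and $R_b$. By (2) and the definition of $W_m$, the morphism $\mathcal S\to\mathcal S^0$ is birationally a tower of vector bundles, each a subbundle of $\operatorname{End}V$.

The bundle $\mathcal D$ is pulled back from $\mathcal S^0$. Let $\mathcal X^0$ be its total space over $\mathcal S^0$. Then
$$\operatorname{Tot}(\mathcal D)=\mathcal S\times_{\mathcal S^0}\mathcal X^0\longrightarrow\mathcal X^0 \tag{3}$$
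is birationally a tower whose linear parts are $\preceq\operatorname{End}V$.

The maps of maximal rank form an open orbit of $\mathrm{GL}_a\times\mathrm{GL}_b$ in $\operatorname{Hom}(\mathbb C^a,\mathbb C^b)$. The stabilizer is isomorphic to the parabolic subgroup preserving the image (if $a\le b$) or the kernel (if $a\ge b$). Its quotient by its unipotent radical is
$$\mathrm{GL}_{\min(a,b)}\times\mathrm{GL}_{|a-b|}.$$
The composition factors of $\mathbb C^a$ and $\mathbb C^b$ under the stabilizer are standard representations of these two factors.

Thus $\mathcal X^0$ has a unipotent map to the standard stack $\mathcal S^1$ obtained from $\mathcal S^0$ by replacing $R_a\times R_b$ with $R_{\min(a,b)}\times R_{|a-b|}$. A factor $R_0$ is omitted. The index is unchanged, the tautological bundles satisfy $V\preceq V^1$, and
$$|\mathcal S^1|=|\mathcal S|-\min(a,b)<|\mathcal S|.$$
By (1), the tower (3) is admissible for $\mathcal X^0\dashrightarrow\mathcal S^1$. The induction hypothesis applies to it and completes the proof. ∎

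**Lemma 3.4.** *Suppose that $\mathcal X$ has general stabilizer $\mathbb G_m$ and has a unipotent map to a standard stack of index $d$.*

1. *For some $n$, we have $\mathcal X\sim\mathbb A^n\times R_1$ if $d=1$, and $\mathcal X\sim\mathbb A^n\times W_d$ if $d\ge2$.*
2. *If $d^2$ divides $\dim\mathcal X$, then $\mathcal X\sim[\operatorname{Mat}_d^{\,p}/\mathrm{GL}_d]$ with $p=1+\dim\mathcal X/d^2$. Moreover, $p\ge2$ if $d\ge2$.*

*Proof.* A torus has no nontrivial unipotent subgroup, so the unipotent map is birational by Lemma 2.1. A standard stack with one-dimensional general stabilizer has exactly one block, which is $R_1$ or of type $W$. This proves part 1, and part 2 for $d=1$.

Let $d\ge2$. Then $\dim\mathcal X\ge\dim W_d=d^2-d-1>0$, so $p\ge2$. Applying (2) to the traceless part of the first matrix gives
$$[\operatorname{Mat}_d^{\,p}/\mathrm{GL}_d]\sim[(\mathfrak t_d\oplus\mathbb C\oplus\operatorname{Mat}_d^{\,p-1})/N_d].$$
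Keeping $\mathfrak t_d$ and the off-diagonal part of the second matrix makes this a vector bundle over $W_d$. By Lemma 2.2(2) it is birational to $\mathbb A^{n'}\times W_d$. Comparing dimensions gives $n'=n$. ∎

## 4. Families of sheaves

Let $Y$ be a smooth projective curve or surface. The stack $\operatorname{Coh}(Y)$ of coherent sheaves need not be smooth or irreducible. It is a countable union of open substacks of finite type.

A *family* is a stack $\mathcal A$, in the sense of Section 2, with a morphism to $\operatorname{Coh}(Y)$ that is fully faithful on points. We identify its points with the corresponding sheaves.

A finite-dimensional $\mathbb C$-algebra is spanned by its units. So a simple $\operatorname{End}(E)$-module is an irreducible representation of $\operatorname{Aut}(E)$.

**Definition.** A family is *good of index $m$* if it has a unipotent map $f$ to a standard stack of index $m$ such that, for general $E$, every simple $\operatorname{End}(E)$-module is a composition factor of the $\operatorname{Aut}(E)$-module $V_{f(E)}$.

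**Lemma 4.1.** *Let $\mathcal A$ and $\mathcal B$ be families such that*
$$\operatorname{Hom}(A,B)=0=\operatorname{Ext}^2(B,A)\qquad\text{for all }A\in\mathcal A,\ B\in\mathcal B. \tag{4}$$
*Then the stack $\mathcal A*\mathcal B$ of extensions $0\to A\to E\to B\to0$ is a family, via the middle term $E$. Its dimension is $\dim\mathcal A+\dim\mathcal B-\chi(B,A)$. If $\mathcal A$ and $\mathcal B$ are good of indices $a$ and $b$, then $\mathcal A*\mathcal B$ is good of index $\gcd(a,b)$.*

*Proof.* Since $\operatorname{Ext}^2(B,A)=0$, the complex $R\operatorname{Hom}(B,A)$ on $\mathcal A\times\mathcal B$ is locally a complex of vector bundles $K^0\to K^1$. The stack of extensions is locally $[K^1/K^0]$. It is therefore smooth, irreducible and of the stated dimension.

Since $\operatorname{Hom}(A,B)=0$ for all pairs, every homomorphism between middle terms preserves the given subsheaves. So taking the middle term is fully faithful on points, and $\mathcal A*\mathcal B$ is a family.

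Now suppose $\mathcal A$ and $\mathcal B$ are good. Their product has a unipotent map to a standard stack of index $\gcd(a,b)$, with tautological bundle $V=V_{\mathcal A}\oplus V_{\mathcal B}$. On a dense open substack, the spaces $\operatorname{Ext}^1(B,A)$ form a vector bundle $\mathcal E$.

Taking the extension class defines a unipotent map $\mathcal A*\mathcal B\dashrightarrow\operatorname{Tot}(\mathcal E)$. Indeed, isomorphisms of the end terms lift exactly when they match the extension classes, and the lifts form a torsor under $\operatorname{Hom}(B,A)$.

The space $\operatorname{Ext}^1(B,A)$ is an $(\operatorname{End}A,\operatorname{End}B)$-bimodule. Its composition factors have the form $S\otimes S'^*$, where $S$ is a simple $\operatorname{End}(A)$-module and $S'$ is a simple $\operatorname{End}(B)$-module. Hence $\mathcal E\preceq\operatorname{End}V$. By Theorem 3.3, $\mathcal A*\mathcal B$ has a unipotent map to a standard stack of index $\gcd(a,b)$, with $V\preceq V'$.

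Finally, the homomorphism $\operatorname{End}E\to\Lambda=\operatorname{End}A\times\operatorname{End}B$ has square-zero kernel. A faithful module over a finite-dimensional algebra contains every simple module as a composition factor. So every simple $\operatorname{End}(E)$-module occurs in $\Lambda$, and hence in the restriction of a simple $\Lambda$-module. For general $E$ it therefore occurs in $V$, and so in $V'$. ∎

An irreducible component $\mathcal C$ of $\operatorname{Coh}(Y)$, with its reduced structure, has a dense open substack $\mathcal C^\circ$ that is smooth, of finite type and disjoint from the other components. This is a family. We call $\mathcal C$ good if $\mathcal C^\circ$ is.

**Lemma 4.2.** *Suppose that the general members of a component $\mathcal C$ lie in the union of countably many families $\mathcal A_\nu$. Then one of these families maps birationally to $\mathcal C$.*

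*Proof.* Each $\mathcal A_\nu$ is reduced, so it maps to $\operatorname{Coh}(Y)_{\rm red}$, in which $\mathcal C^\circ$ is open. The preimage of $\mathcal C^\circ$ in $\mathcal A_\nu$ is open and has constructible image. Since $\mathbb C$ is uncountable, one of these images is dense. Apply Lemma 2.1. ∎

**Lemma 4.3.** *The stack of sheaves on $\mathbb P^1$ of a given class $w$, if nonempty, is good of index $h(w)$.*

*Proof.* It is standard that this stack is smooth and irreducible, of dimension $-\chi(w,w)$. The case $w=0$ is trivial.

In positive rank, the general member is the rigid bundle $\mathcal O(d)^a\oplus\mathcal O(d+1)^b$. Its automorphism group surjects onto $\mathrm{GL}_a\times\mathrm{GL}_b$ with unipotent kernel. This gives a unipotent map to $R_a\times R_b$, omitting any factor $R_0$, with the required property. Also $h(w)=\gcd(a,b)$, since $\mathcal O(d)$ and $\mathcal O(d+1)$ form a basis of $K_0(\mathbb P^1)$.

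A torsion sheaf of length $n$ is the cokernel of a regular pencil of $n\times n$ matrices. As in [BBLR], pass to the open set where a fixed member of the pencil is invertible. These sheaves form the stack $[\operatorname{Mat}_n/\mathrm{GL}_n]$. It is birational to $\mathbb A^1\times T_n$, or to $\mathbb A^1\times R_1$ if $n=1$. The tautological bundle has fibre $H^0(E)$, which is a faithful $\operatorname{End}(E)$-module, and $h(w)=n$. ∎

## 5. Sheaves on rational surfaces

Assume for now that $X\ne\mathbb P^2$. Following [W], call a nonzero torsion-free sheaf $E$ *prioritary* if $\operatorname{Ext}^2(E,E(-F))=0$. Equivalently, $\operatorname{Hom}(E,E(K_X+F))=0$. These sheaves form an open substack $\mathcal P_X$ of $\operatorname{Coh}(X)$.

Let $D$ be zero or an irreducible component of a fibre. Then $F-D$ is linearly equivalent to an effective divisor, so Serre duality gives $\operatorname{Ext}^2(E,E(-D))=0$ for prioritary $E$. Taking $D=0$ shows that $\mathcal P_X$ is smooth, of dimension $-\chi(E,E)$ at $E$.

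Taking $D\cong\mathbb P^1$ shows that
$$\operatorname{Ext}^1_X(E,E)\to\operatorname{Ext}^1_X(E,E|_D)=\operatorname{Ext}^1_D(E|_D,E|_D)$$
is surjective. Flat families of torsion-free sheaves remain flat on restriction to $D$. Hence
$$\text{restriction defines a smooth morphism }\mathcal P_X\to\operatorname{Coh}(D). \tag{5}$$

**Proposition 5.1.** *A component $\mathcal C$ of $\operatorname{Coh}(X)$ whose general member is prioritary of class $v$ is good of index $h(v)$.*

*Proof.* Let $r$ be the rank of $v$. Twisting by a line bundle does not affect the statement. We use induction on the number of blow-ups from the Hirzebruch surface.

*Step 1: $X$ is a Hirzebruch surface.* Let $\sigma$ be a section of $\pi$. After twisting, we may assume that $c_1\cdot F=-b$ with $0\le b<r$.

Among sheaves $G$ on $\mathbb P^1$ of rank $r$ and degree $-b$, those with $H^1(G)\ne0$ have codimension at least two. To see this, note that such a sheaf is an extension
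$$0\to G_1\to G\to\mathcal O(-j)\to0,\qquad j\ge2.$$
The stack of these extensions maps representably to $\operatorname{Coh}(\mathbb P^1)$. It has dimension $-\chi(G,G)+\chi(G_1,\mathcal O(-j))$, and
$$-\chi(G_1,\mathcal O(-j))=(r-1)(j-1)+j-b\ge r+1-b\ge2.$$

By (5), the closed locus of pairs $(E,t)$ with $H^1(E|_{\pi^{-1}(t)})\neq0$ has codimension at least two in $(\mathcal C\cap\mathcal P_X)\times\mathbb P^1$. So a general $E$ has no such fibre, and $R^1\pi_*E=0$.

Also by (5), a general $E$ restricts to $\mathcal O^{r-b}\oplus\mathcal O(-1)^b$ on a general fibre. The torsion-free sheaf $\pi_*E(-\sigma)$ then has rank zero, so it vanishes.

The projective bundle decomposition [O] gives a triangle
$$\pi^*R\pi_*E\to E\to(\pi^*B)(-\sigma),\qquad B\in D^b(\mathbb P^1).$$
Twisting by $-\sigma$ and pushing forward gives $R\pi_*E(-\sigma)\cong B\otimes L[-1]$, where $L=R^1\pi_*\mathcal O(-2\sigma)$ is a line bundle. So $B$ is a sheaf. With $A=\pi_*E$, we obtain an exact sequence
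$$0\to\pi^*A\to E\to(\pi^*B)(-\sigma)\to0. \tag{6}$$

For arbitrary sheaves $A,B$ on $\mathbb P^1$, the end terms of (6) satisfy (4). The Hom group vanishes because $R\pi_*\mathcal O(-\sigma)=0$, and
$$\operatorname{Ext}^2_X((\pi^*B)(-\sigma),\pi^*A)=\operatorname{Ext}^2_{\mathbb P^1}(B,A\otimes\pi_*\mathcal O(\sigma))=0.$$

The functor $\pi^*$ is exact and fully faithful. By Lemma 4.3, the end terms therefore range over countably many good families, of indices $h(A)$ and $h(B)$. By Lemmas 4.1 and 4.2, $\mathcal C$ is good of index $\gcd(h(A),h(B))$. This equals $h(v)$, since
$$K_0(X)=\pi^*K_0(\mathbb P^1)\oplus\pi^*K_0(\mathbb P^1)\cdot[\mathcal O(-\sigma)].$$

*Step 2: blowing up.* Let $\rho:X\to Y$ contract a $(-1)$-curve $C$ in a fibre to a point $y$, and assume the proposition for $Y$. After twisting by a multiple of $C$, statement (5) shows that a general $E\in\mathcal C$ satisfies
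$$E|_C\cong\mathcal O_C^{r-b}\oplus\mathcal O_C(-1)^b,\qquad0\le b<r.$$
In particular, $E$ is locally free near $C$.

Let $E'$ be the kernel of $E\to\mathcal O_C(-1)^b$. It is locally free near $C$. Its restriction to $C$ is an extension of $\mathcal O_C^{r-b}$ by $\mathcal O_C(-1)^b\otimes\mathcal O(-C)=\mathcal O_C^b$, so it is trivial. A bundle that is trivial on a $(-1)$-curve descends under the contraction [Sw]. We thus have
$$0\to\rho^*G\to E\to\mathcal O_C(-1)^b\to0, \tag{7}$$
with $G$ torsion-free on $Y$ and locally free at $y$.

For any such $G$, all the groups $\operatorname{Ext}^q(\rho^*G,\mathcal O_C(-1))$ vanish, and
$$\operatorname{Ext}^2(\mathcal O_C(-1),\rho^*G)=\operatorname{Hom}(\rho^*G,\mathcal O_C(-2))^*=0.$$
So the end terms of (7) satisfy (4). Since $F\cdot C=0$, we also get
$$\operatorname{Ext}^2_Y(G,G(-F))=\operatorname{Ext}^2_X(\rho^*G,\rho^*G(-F))\cong\operatorname{Ext}^2_X(\rho^*G,E(-F)).$$
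The last group is a quotient of $\operatorname{Ext}^2(E,E(-F))=0$. Hence $G$ is prioritary.

On sheaves locally free at $y$, the functor $\rho^*$ is fully faithful and preserves flat families. By induction, the sheaves $\rho^*G$ range over countably many good families, of index $h(G)$. The sheaf $\mathcal O_C(-1)^b$ forms the good family $B\mathrm{GL}_b$, of index $b$.

By Lemmas 4.1 and 4.2, $\mathcal C$ is good of index $\gcd(h(G),b)$. This equals $h(v)$, since $K_0(X)=\rho^*K_0(Y)\oplus\mathbb Z[\mathcal O_C(-1)]$. ∎

We now remove the prioritary hypothesis. Let $E$ be any nonzero torsion-free sheaf. Take the Harder–Narasimhan filtration of its restriction to the generic fibre of $\pi$, and saturate it in $E$. This gives a filtration
$$0=E_0\subset E_1\subset\dots\subset E_\ell=E. \tag{8}$$
The quotients $G_i=E_i/E_{i-1}$ are torsion-free and restrict to $\mathcal O(d_i)^{r_i}$ on a general fibre, with $d_1>\dots>d_\ell$.

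**Theorem 5.2.** *Let $X$ be any smooth projective rational surface. Let $\mathcal C$ be a component of $\operatorname{Coh}(X)$ whose general member is torsion-free of class $v\ne0$. Then $\mathcal C$ is good of an index $m$ such that $m\mid h(v)$ and $m^2\mid\dim\mathcal C$. If $X\neq\mathbb P^2$, one can take*
$$m=\gcd(h(G_1),\dots,h(G_\ell)),$$
*where the $G_i$ are the quotients in (8) for a general member of $\mathcal C$.*

*Proof.* Suppose first that $X\ne\mathbb P^2$. Let $\mathcal P_d$ be the open substack of nonzero torsion-free sheaves whose restriction to a general fibre is a sum of copies of $\mathcal O(d)$.

A homomorphism to a torsion-free sheaf is zero if it vanishes on a general fibre. Since $(K_X+F)\cdot F=-2$, it follows that $\mathcal P_d\subset\mathcal P_X$. By Proposition 5.1, $\mathcal P_d$ is a countable union of good open families, each of index equal to the divisibility of its class.

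Choose such families $\mathcal A_i\subset\mathcal P_{d_i}$, of classes $v_i$, with $d_1>\dots>d_\ell$. Let $A$ be an iterated extension of members of $\mathcal A_1,\dots,\mathcal A_{i-1}$, and let $B\in\mathcal A_i$. Comparing degrees on a general fibre, and using $K_X\cdot F=-2$, we get
$$\operatorname{Hom}(A,B)=0,\qquad\operatorname{Ext}^2(B,A)=\operatorname{Hom}(A,B(K_X))^*=0.$$
Repeated use of Lemma 4.1 shows that
$$(\cdots(\mathcal A_1*\mathcal A_2)*\cdots)*\mathcal A_\ell$$
is a good family of index $m=\gcd_i h(v_i)$. Its dimension is $-\sum_{i\le j}\chi(v_j,v_i)$, which is divisible by $m^2$. Its class is $\sum v_i$, which is divisible by $m$.

By (8), these countably many families contain all nonzero torsion-free sheaves. Lemma 4.2 gives the result.

If $X=\mathbb P^2$, choose a point $y$ at which the general member of $\mathcal C$ is locally free. Let $\rho:\mathbb F_1\to\mathbb P^2$ be its blow-up. Then $\rho^*$ identifies the stack of torsion-free sheaves locally free at $y$ with the open stack of torsion-free sheaves on $\mathbb F_1$ that are trivial on the exceptional curve; the inverse is $\rho_*$. This identification preserves endomorphism algebras and $h$, so the previous case applies. ∎

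## 6. Proofs of the main results

**Proof of Theorem A.** The stack of stable sheaves is open in $\operatorname{Coh}(X)$ and is a $\mathbb G_m$-gerbe over $M_H(v)$. So $M$ corresponds to a component $\mathcal C$ of $\operatorname{Coh}(X)$ whose general stabilizer consists of scalars and whose field of rational functions is $\mathbb C(M)$. Theorem 5.2 and Lemma 3.4 give
$$\mathcal C\sim[\operatorname{Mat}_m^{\,p}/\mathrm{GL}_m],\qquad m\mid h(v),$$
with $p\ge2$ if $m\ge2$. This proves the first assertion.

Suppose $H\cdot(K_X+F)<0$. Every stable $E$ is $\mu$-semistable, so $\operatorname{Hom}(E,E(K_X+F))=0$. By Proposition 5.1, $\mathcal C$ is good of index $h(v)$. Its dimension $-\chi(v,v)$ is divisible by $h(v)^2$. Lemma 3.4 therefore applies with index $h(v)$.

Suppose $X=\mathbb P^2$, and pull back to $\mathbb F_1$ as in the proof of Theorem 5.2. We have $\mathcal O(K_{\mathbb F_1}+F)=\rho^*\mathcal O(-2)$, and $\operatorname{Hom}(E,E(-2))=0$ for stable $E$. So $\rho^*E$ is prioritary and the same argument applies.

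For large $c_2$ we use the following known fact [HL, Theorems 4.C.7, 5.2.5 and 9.4.3]. For fixed $r\geq2$, $c_1$ and polarizations $H,H'$, the spaces $M_H(v)$ and $M_{H'}(v)$ are nonempty, irreducible and birational when $c_2\gg0$. Apply it to $H'=H+nF$, with $n$ so large that $H'\cdot(K_X+F)<0$. In rank one, $h(v)=1$ and there is nothing more to prove. ∎

**Proof of Corollary B.** For $m=1$ the field in Theorem A is rational. For $m\ge2$ and $p\ge2$, Lemma 2.2(2) shows that it is purely transcendental over $Z(m)$, of transcendence degree $(p-2)m^2$. Part 1 and the stable rationality in part 2 now follow from the results on $Z(m)$ quoted in the introduction.

Fix $r$ and $c_1$ and let $c_2\to\infty$. Then $m$ ranges over divisors of $r$, while $\dim M\ge1-\chi(v,v)\to\infty$. So $p\to\infty$. A stably rational field becomes rational after adjoining sufficiently many variables, which completes part 2.

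One direction of part 3 follows from Theorem A. For the other, take $r=m$, $c_1=0$ and $c_2=mn$ with $n\gg0$. Then $\chi=m(1-n)$, so $h(v)=m$. The space $M_H(v)$ is nonempty, and by Theorem A its function field is purely transcendental over $Z(m)$. ∎

**Remark.** Theorem A fails in rank zero. Blow up ten points on a smooth plane cubic, and let $C$ be its strict transform. Since $C^2=-1$, it is the only effective divisor in its class. The reduced moduli space of stable one-dimensional sheaves with $c_1=C$ and $\chi=1$ is the elliptic curve $\operatorname{Pic}^1(C)$, although the class is primitive.
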